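# Random Transverse Field Ising model in $d\ge2$: critical exponents via a renormalization by inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical exponents of the Random Transverse Field Ising model in $d\ge 2$ are known from simulations and from numerical implementations of approximate decimation rules. We introduce a renormalization in which every step is an inequality for the quantum Hamiltonian itself. For the usual box distributions, we prove that the typical critical correlation is at least $\exp(-C|x|^{\gamma})$ with $\gamma<1$, and that the typical correlation length diverges at least as a power. In terms of exponents, $\psi<1$ and $\nu_{typ}>0$. When the logarithms of the fields have a power-law tail of index $\alpha$ slightly above $d$, we prove Infinite Disorder scaling with the exact exponent $\psi=d/\alpha$. This exponent governs the mean of the log-correlation, its width, and the log-gap.

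## I. Introduction

Strong Disorder Renormalization can be solved analytically for the random quantum Ising chain [1]. In higher dimensions it has been implemented numerically [2,3], with the estimates $\psi=0.48(2)$ and $\nu=1.24(2)$ in $d=2$ [3]. Monthus and Garel [4] fixed the order of decimations in advance. They obtained $\psi\simeq0.5$ and $\nu_{FS}\simeq1.3$, and measured the exponent $\nu_{typ}\simeq0.64$ of the typical correlation length. They also stressed that, without exact results in $d=2$, their procedure could not be justified by a proof. Quantum Monte Carlo [5,6] gives independent but again numerical information. For Lévy-distributed log-couplings, Karevski et al. [7] derived $\psi=1/\alpha$ in $d=1$ and found varying exponents numerically in $d=2$.

Rigorous work has established the existence of the two phases [8–10] and a bound on a finite-size correlation exponent [11]. Activated scaling is also understood at the percolation threshold of diluted magnets [12]. To our knowledge, for undiluted disorder in $d\ge2$, it had not been proved that the typical correlation length diverges, and no exact value of $\psi$ had been derived.

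Here we obtain both. As in [4], the order of operations is fixed a priori, but the decimation rules are replaced by an alternative. At each scale, either most blocks screen correlations, or they offer shortcuts that lower the decay rate by a fixed factor. If the second case is rare among the scales, the system lies strictly inside the disordered phase. At criticality it must therefore be frequent, which yields a power law.

Our treatment of the disordered phase is a multiscale analysis in the spirit of [8,10]. Shortcuts at many scales were used to prove a strict exponent inequality for percolation in [13]. The comparison of nearby fields follows the idea of [11].

The plan is as follows. Section II states the results and defines the renormalization. Sections III and IV give finite-size criteria for the two phases. Section V proves the theorems, and Section VI concludes. The standard tools are listed in the Appendix.

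## II. Renormalization by inequalities

### A. Model

On $\mathbb Z^d$, $d\ge2$, consider

$$
\mathcal H=-\sum_{\langle x,y\rangle}J_{xy}\sigma^z_x\sigma^z_y-\sum_x h_x\sigma^x_x,\qquad h_x=he^{-R_x}. \tag{1}
$$

The $J_{xy}$ are uniform on $[0,1]$. The $R_x\ge 0$ satisfy

$$
P(R_x>t)=(1+t/\alpha)^{-\alpha},\qquad d<\alpha\le\infty, \tag{2}
$$

and all these variables are independent. For $\alpha=\infty$ the right side is $e^{-t}$, so $h_x$ is uniform on $[0,h]$. This is the model of [4].

An overbar denotes the disorder average, and $\|Z\|=\big(\overline{|Z|^{2d}}\big)^{1/(2d)}$. We write $|x|$ for the sup norm, $B(x,r)$ for its balls, and $\sigma$ for $\sigma^z$.

Let $\langle\cdot\rangle_{\Lambda,\tau}$ be the imaginary-time measure on $\Lambda\times[-\tau,\tau]$ with free boundaries. The case $\tau=\infty$ is the ground state in $\Lambda$, and then we omit $\tau$. Define

$$
D_{\Lambda,\tau}(x,y)=-\ln\langle\sigma_x(0)\sigma_y(0)\rangle_{\Lambda,\tau}.
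$$

By (A2), this satisfies the triangle inequality and decreases when $\Lambda$, $\tau$, $J$ or $R$ increases. Let $D$ be its infinite-volume limit. Let $\epsilon(\Lambda)$ be the gap between the ground state and the lowest state odd under spin reversal.

### B. Results

The typical correlation is $\exp(-\overline{D})$. In the scaling theory [2], it has the same exponents as the renormalized coupling measured in [4]. By subadditivity, the limit

$$
\mu(h)=\frac1{\xi_{typ}}=\lim_{r\to\infty}\frac{\overline{D(0,re_1)}}{r}
$$

exists, and it is nondecreasing in $h$. Call the system *ordered* if $\limsup_{|x|\to\infty}\langle\sigma_0\sigma_x\rangle>0$ with positive probability. The edges of the two phases are

$$
h_c=\inf\{h:\mu(h)>0\},\qquad h_o=\sup\{h:\text{the system is ordered}\}.
$$

We do not assume that they coincide.

**Theorem 1.** There is $\theta\in(0,1/4]$, depending only on $d$, such that the following holds for every $\alpha\in(d,\infty]$ and every $\gamma$ with $\max(d/\alpha,1-\theta)<\gamma<1$. One has $0<h_o\le h_c<\infty$, and

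$$
\|D(0,x)\|\le C|x|^{\gamma}\qquad (h\le h_c), \tag{3}
$$

$$
\xi_{typ}(h)\ge c\,(h-h_c)^{-(1-\gamma)/d}\qquad(h_c<h\le2h_c). \tag{4}
$$

**Theorem 2.** Let $d<\alpha<d/(1-\theta)$ and $\psi=d/\alpha$. For every $h\in[h_o,h_c]$, as $|x|\to\infty$,

$$
\overline{D(0,x)}=|x|^{\psi+o(1)},\qquad
\big[\operatorname{Var}D(0,x)\big]^{1/2}=|x|^{\psi+o(1)},\qquad
\overline{\langle\sigma_0\sigma_x\rangle}\ge|x|^{-2d-o(1)}. \tag{5}
$$

For a cube $\Lambda_L$ of side $L$, the ratio $\ln\big(-\ln\epsilon(\Lambda_L)\big)/\ln L$ tends to $\psi$ in probability.

### C. Blocks and elementary bounds

Fix

$$
K=3^{4d},\qquad \ell_j=K^j,\qquad p=\min\big\{e^{-4}K^{-3d},\ (4\cdot3^d)^{-2\cdot3^d}\big\}.
$$

Partition $\mathbb Z^d$ into nested cubes of side $\ell_j$, called blocks of level $j$. For a cube $B$, let $B^+$ be the concentric cube with three times the side. The constants $C_1,k,n,\eta,\theta$ below depend only on $d$. Generic constants $C,c$ may also depend on the fixed exponents and on the range of $h$.

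We will construct numbers $A_j=a_j\ell_j$, with $a_j/2\le a_{j+1}\le a_j$, such that

$$
\big\|D_{B(0,2\ell_j),\,e^{A_j}}(0,\ell_je_1)\big\|\le A_j. \tag{6}
$$

Thus $a_j$ bounds the decay rate at level $j$, and $\mu\le a_j$.

At level $0$, ask for no cut on the two lines and at least one bridge between them during $[-1,1]$. By (A1), the distance in (6) is then at most $\ln(1/J_{0e_1})+C(1+h)$. So (6) holds for any large $A_0$, uniformly for bounded $h$. Since $A_j\ge A_0(K/2)^j$, a large $A_0$ also makes $A_j$ exceed any prescribed multiple of $1+\ln\ell_j$. We use this without further comment.

Concatenating $K$ steps shows that $a_{j+1}=a_j$ is always allowed.

**Lemma 1.** Suppose (6) holds up to level $j$. For a cube $B$ of side $\ell_j$, put $\Delta(B)=\max_{x,y\in B}D_{B^+,e^{A_j}}(x,y)$. Then $\|\Delta(B)\|\le C_1A_j$, with $C_1\ge1$.

*Proof.* By the base-$K$ expansion, each site is joined to the corner of $B$ by at most $dK$ grid steps of each length $\ell_i$, $i<j$. There are at most $dK^{d(j-i)}$ possible steps of length $\ell_i$. The largest of their costs therefore has norm at most

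$$
(dK^{d(j-i)})^{1/(2d)}A_i\le 2\,(2/\sqrt K)^{j-i}A_j .
$$

Summing over $i$ proves the claim. ∎

The next lemma replaces the decimation of a bond between two slow clusters.

**Lemma 2.** Let $a,b$ be space-time points, and let $W_1,\dots,W_N$ be disjoint space-time boxes containing points $a_r,b_r\in W_r$. Suppose that, for every $r$,

$$
\langle\sigma_{a_r}\sigma_{b_r}\rangle_{W_r}\ge 1/N,\qquad
\langle\sigma_a\sigma_{a_r}\rangle\ge q,\qquad
\langle\sigma_b\sigma_{b_r}\rangle\ge q,
$$

where the first correlation has free boundaries on $W_r$. Then $\langle\sigma_a\sigma_b\rangle\ge q^4/4$.

*Proof.* Discretize time. Sample the random-cluster configuration $\omega$ edge by edge from independent uniform variables. Sample the free configuration $\omega_r$ of each $W_r$ in the same order, from the uniforms of its own edges. By monotonicity (A1), all these configurations are increasing functions of the uniforms, and $\omega\ge\omega_r$ on $W_r$.

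The events $\{a_r\leftrightarrow b_r\text{ in }\omega_r\}$ are independent and increasing. Using auxiliary uniforms, shrink them to independent increasing events $F_r$ of probability exactly $f=q^2/(2N)$. Let $E_r=\{a\leftrightarrow a_r,\ b\leftrightarrow b_r\text{ in }\omega\}$. Harris' inequality gives $\Pr(E_r\cap F_r)\ge q^2f$. Hence

$$
\langle\sigma_a\sigma_b\rangle\ge\Pr\Big(\bigcup_r (E_r\cap F_r)\Big)\ge Nq^2f-\tfrac12N^2f^2=\tfrac38q^4 .
$$

The margin allows passage to continuous time. ∎

### D. The renormalization rule

Put $T=e^{A_j/32}$. Call a block $B$ of level $j$ *good* if

$$
\epsilon(B^+)\ge1/T,\qquad
\langle\sigma_x\sigma_y\rangle_{B^+}\le T^{-3}\ \text{ for all }x,y\in B^+\text{ with }|x-y|\ge\ell_j-1 .
$$

Fix an integer $k$ with $K^k\ge1200\,C_1$.

**Lemma 3.** There are $n\ge1$ and $\eta\in(0,1/2)$ with the following property. Suppose (6) holds up to level $j\ge k$, with $a_{j-k}=a_j$. If $P(B\text{ is not good})>p/2$, then (6) holds at level $j+n$ with $a_{j+n}=(1-\eta)a_j$.

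*Proof.* Write $\ell=\ell_j$, $A=A_j$, $\ell'=\ell_{j-k}$ and $A'=A_{j-k}=K^{-k}A$. Call the blocks of level $j-k$ *small*. Each satisfies $\Delta\le2C_1A'$ with probability at least $1/2$. The disorder events that we intersect below are all increasing in $(J,R)$, so Harris' inequality applies to them.

We first find an integer $m\le6K^k$ such that

$$
Z=D_{B(0,8\ell),e^A}(0,m\ell'e_1)\quad\text{satisfies}\quad P(Z\le mA'/2)\ge p_1, \tag{7}
$$

where $p_1>0$ depends only on $d$. One of the following two cases has probability at least $p/4$.

*(i) The gap condition holds, but some distant pair $x,y$ has correlation above $T^{-3}$.*

By (A5), restricting time to $[-T^2,T^2]$ leaves a correlation at least $T^{-4}$. So $D_{B^+,T^2}(x,y)\le A/8$.

By pigeonhole, with probability at least $p/[4(3K^k)^{2d}]$ such a pair lies in two specified small blocks. Their corners differ by a vector $v\in\ell'\mathbb Z^d$ with $\ell-\ell'\le|v|\le3\ell$. Add the bounds on $\Delta$ for these two blocks. Then, with probability bounded below,

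$$
D_{B(0,4\ell),e^A}(0,v)\le A/8+4C_1A' .
$$

By lattice symmetry we may assume $v_1=|v|$. The same estimate holds for $(v_1,-v_2,\dots,-v_d)$. Concatenating the two displacements gives (7) with $m=2v_1/\ell'$, because the total cost is at most $A/4+8C_1A'\le A/2$, while $mA'\ge A$.

*(ii) $\epsilon(B^+)<1/T$.*

By (A6), there are $x,y\in B^+$ with

$$
\langle\sigma_x(0)\sigma_y(T)\rangle_{B^+,T}\ge q_0=\big[2e(3\ell)^d\big]^{-1}.
$$

By (A4), $\langle\sigma_x(0)\sigma_y(t)\rangle_{B^+,3T}\ge q_0$ for all $t\in[0,T]$. Thus $y$ is *slow*, meaning that

$$
\langle\sigma_y(0)\sigma_y(t)\rangle_{B^+,3T}\ge q_0^2\qquad(0\le t\le T).
$$

Some specified small block contains a slow site with probability at least $p/[4(3K^k)^d]$. Translate its corner to $0$, and take $m=\lceil10C_1\rceil$. With probability bounded below, the following occur together:

- This block contains a slow site $y$, and its translate by $m\ell'e_1$ contains a site $y'$ that is slow in the translated region.
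- Both blocks have $\Delta\le2C_1A'$.
- The $m$ straight steps between their corners cost at most $2mA'$.

Then $y$ and $y'$ have correlation at least $e^{-3mA'}$ in a time window of length $2e^{A'}$. Since $K^k\ge32(3m+2)$, the interval $[0,T]$ contains at least $e^{3mA'}$ disjoint such windows. Lemma 2 bounds the distance from $y$ to $y'$ by $\ln(4q_0^{-8})\le A'$. Hence $Z\le(4C_1+1)A'\le mA'/2$, which proves (7).

*Using the shortcut.* The straight path gives $\|Z\|\le mA'$. Let $P_0$ be the probability in (7). Since $2d\ge4$, Hölder's inequality gives

$$
\overline Z\le mA'\big[P_0/2+(1-P_0)^{3/4}\big]\le mA'(1-p_1/4).
$$

Cover the segment from $0$ to $K^n\ell e_1$ by consecutive translates of $Z$, followed by fewer than $m$ straight steps. The translates split into a bounded number of independent families. By the Marcinkiewicz–Zygmund inequality, the total cost has norm at most

$$
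(1-p_1/4)K^nA+C(d)\,K^{n/2}A .
$$

Take $\eta=p_1/8$ and $n$ large. The regions and time windows used fit inside those required by (6). ∎

### E. The flow

We now define the $a_j$. Start at level $i=0$ and keep $a$ constant. Test the levels $j=i+k,\ i+k+1,\dots$ in turn. Call a tested level *regular* if its blocks are good with probability at least $1-p/2$.

At the first level $j$ that fails, keep $a$ constant up to level $j+n-1$, and multiply it by $1-\eta$ at level $j+n$. Then restart with $i=j+n$. Lemma 3 ensures (6) at every level. Failed and untested levels are called *irregular*.

The irregular levels form disjoint intervals of length at most $n+k$. Each interval, except the initial one, contains one reduction of $a$. Set

$$
\theta=\min\Big\{\frac14,\ \frac{\eta}{4d(n+k)\ln K}\Big\}.
$$

Counting the reductions gives, for $m<j$ and $b\ge1$,

$$
\frac{a_j}{a_m}\ge\frac1b\Big(\frac{\ell_m}{\ell_j}\Big)^{\theta}
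\ \Longrightarrow\
\#\{\text{irregular levels in }(m,j]\}\le\frac{j-m}{4d}+C(d)(1+\ln b). \tag{8}
$$

## III. Analysis of the disordered phase

Define

$$
G_\Lambda(x,y)=\int_{-\infty}^{\infty} dt\,\langle\sigma_x(0)\sigma_y(t)\rangle_\Lambda,\qquad
\phi_\ell(u)=\sum_{w\in S,\ v\notin S}G_S(u,w)J_{wv},\quad S=B(u,\ell-1).
$$

Call a block $B$ of side $\ell$ *$(X,Y)$-screening* if

$$
\phi_\ell(u)\le e^{-X}\ \text{ for all }u\in B,\qquad\text{and}\qquad\epsilon(B^+)\ge e^{-Y}.
$$

We always require $X,Y\ge3d\ln\ell$. This event depends only on the disorder in $B^+$. It is therefore independent for blocks whose indices agree modulo $3$.

In a good block, (A4) and (A5) bound each term $G_S(u,w)$ of $\phi_\ell$ by

$$
\int dt\,\min(T^{-3},e^{-|t|/T})=2T^{-2}(1+3\ln T).
$$

So a good block of level $j$ is $(A_j/32,A_j/32)$-screening.

Put $\psi_0=\max(d/\alpha,1/2)$, so that $P(R_x>t)\le Ct^{-d/\psi_0}$. The constants in this section are uniform for $h\ge h_0>0$.

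### A. Flow of the gap

**Lemma 4.** Fix a small $s>0$. Let $L=\ell_i$ be large and $m_*=\lfloor(1-6s)i\rfloor$. Let $\mathcal R\subset[1,m_*]$ be a set of levels with the following properties.

- At each level $m\in\mathcal R$, blocks are $(X_m,Y_m)$-screening with probability at least $1-p$.
- For every $m$, at most $(i-m)/(4d)+2si$ levels of $(m,m_*]$ lie outside $\mathcal R$.

Then a block $B$ of level $i$ satisfies, with probability at least $1-CL^{-2s}$,

$$
-\ln\epsilon(B^+)\le L^{\psi_0+9ds}+2\max_{m\in\mathcal R}Y_m .
$$

*Proof.* Examine all blocks of level $m_*$ in $B^+$, and proceed downwards. Stop at an examined block if its level is in $\mathcal R$ and it is screening. Otherwise examine its $K^d$ children. Examined blocks of level $0$ are single sites, called *leaves*. The stopped blocks and the leaves partition $B^+$.

*Counting blocks.* Define

$$
U_{m_*}=(3L/\ell_{m_*})^d,\qquad
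U_{m-1}=\begin{cases}3^dU_m&m\in\mathcal R,\\ K^dU_m&m\notin\mathcal R,\end{cases}
\qquad w_m=U_m/K^d .
$$

The hypothesis on $\mathcal R$ and the identity $3^d=K^{1/4}$ give

$$
U_m\le CL^{8ds}(L/\ell_m)^{1/2}. \tag{9}
$$

Call a family of level-$m$ blocks *admissible* if it can be obtained by subdividing at most $3^dw_{m'}=w_{m'-1}$ blocks at each higher level $m'\in\mathcal R$, and all blocks at the other levels. Such a family has at most $U_m$ members. The number of admissible families is at most

$$
\prod_{m'>m}(eK^d)^{w_{m'-1}}\le(eK^d)^{2w_m}.
$$

Choose $t_m=C\ell_m^{\psi_0}$ so that $\ell_m^dP(R_x>t_m)\le p$. For a fixed admissible family, binomial bounds give the following.

- If $m\in\mathcal R$, the probability of more than $3^dw_m$ non-screening members is at most $3^d(eK^dp)^{w_m}$. To see this, separate the members into $3^d$ independent classes.
- The probability of more than $U_m$ sites with $R_x>t_m$ is at most $(ep)^{U_m}$.

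Since $p\le e^{-4}K^{-3d}$, a union bound excludes both events for all admissible families, except with probability $C\sum_me^{-w_m}\le Ce^{-cL^{6ds}}$. By downward induction, the families actually examined are then admissible.

Also, $\max_{B^+}R_x\le L^{\psi_0+s}$ except with probability $CL^{-2s}$. Each leaf lies in an examined block at every level. Sorting the leaves by the value of $R_x$ and using (9) with $\psi_0\ge1/2$, we get

$$
\sum_{\text{leaves}}R_x\le U_0t_0+\sum_{m<m_*}U_mt_{m+1}+U_{m_*}L^{\psi_0+s}\le C\,i\,L^{\psi_0+8ds}. \tag{10}
$$

There are at most $2U_0$ stopped blocks and leaves in total.

*Disconnecting a time slice.* Let $u$ belong to a stopped block of side $\ell$ with parameters $(X,Y)$. Consider the event that the cluster of $(u,0)$ leaves $B(u,\ell-1)\times[-e^{2Y},e^{2Y}]$. By (A3) and (A5), under any boundary condition its probability is at most $e^{-X}+2(2\ell)^d\exp(-e^Y)$. So all points of the block at time $0$ are confined with probability at least $1/2$.

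For a leaf $x$, require a cut in each of $[-1,0]$ and $[0,1]$, and no bridge at $x$ during $[-1,1]$. By (A1), this has probability at least $e^{-2R_x-C}$.

All these events are decreasing. Put $\tau=2\max_me^{2Y_m}$. By FKG and (10), the slab $B^+\times[-\tau,\tau]$ has no crossing in the time direction with probability at least $e^{-\Gamma}$, where $\Gamma\le CiL^{\psi_0+8ds}$. This holds conditionally on any configuration outside the slab. Therefore

$$
\langle\sigma_x(0)\sigma_x(t)\rangle_{B^+}\le(1-e^{-\Gamma})^{\lfloor t/2\tau\rfloor}.
$$

By (A5), $\epsilon(B^+)\ge e^{-\Gamma}/(2\tau)$, which proves the lemma. ∎

### B. Flow of the correlations

**Lemma 5.** Suppose blocks of side $\ell$ are screening, with first parameter $X$, with probability at least $1-p'$, where $p'\le p$. Put

$$
\zeta=3^d\ln(4\cdot3^d)/\ln(1/p')\le1/2 .
$$

Let $B$ be a block of side $L>\ell$, and let $Y$ satisfy $\ln[4d(2L)^d]\le Y<X/2$. Outside an event of probability $4(L/\ell)^d2^{-L/\ell}$, the condition $\epsilon(B^+)\ge e^{-Y}$ implies, for all $u\in B$,

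$$
-\ln\phi_L(u)\ge\big[(1-\zeta)L/\ell-2\big](X-2Y)-4Y. \tag{11}
$$

*Proof.* Two $\ell$-blocks are adjacent if they touch, including diagonally. Consider self-avoiding chains of $M$ adjacent blocks starting at a given block. The probability that one of them contains at least $\zeta M$ non-screening blocks is at most

$$
3^{dM}2^M(p')^{\zeta M/3^d}=2^{-M}.
$$

Exclude this event for all starting blocks in $B$ and all $M\ge L/\ell-1$.

Let $\Lambda=B(u,L-1)$ and $|w-u|=L-1$. Put $f(x)=G_\Lambda(x,w)$, which is at most $2e^Y$ by (A5). Starting from $x=u$, apply the Simon–Lieb inequality (A3) repeatedly.

- If $x$ lies in a screening block and $|x-w|\ge\ell$, use the region $B(x,\ell-1)\cap\Lambda$. This gives $f(x)\le e^{-X}f(v)$ for some $v$ in an adjacent block.
- If $x$ lies in a connected cluster of non-screening blocks that does not contain $w$, use that cluster intersected with $\Lambda$. This gives $f(x)\le e^{2Y}f(v)$ for some $v$ in an adjacent screening block.

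Steps of the second kind are never consecutive. If the procedure never stops, then $f(u)=0$.

Suppose it stops after $N$ steps of the first kind. It has then produced a chain from the block of $u$ to the block of $w$, or to a neighbour of it, containing at most $N+1$ screening blocks. After erasing loops, the chain still has at least $L/\ell-1$ blocks. Hence $N\ge(1-\zeta)L/\ell-2$.

Finally, $f(u)\le2e^{3Y}e^{-N(X-2Y)}$. Summing over the boundary edges of $\Lambda$ gives (11). ∎

### C. Finite-size criterion

**Proposition 6.** Fix $\gamma\in[3/4,1)$ with $\gamma>d/\alpha$, and fix $C_0$. There is $j_0$ with the following property. Suppose that for some $j\ge j_0$ there are $\lambda\ge\ell_j^{\gamma-1}$ and a set $\mathcal R\subset[1,j]$ containing $j$ such that:

1. At each level $m\in\mathcal R$, blocks are $(X_m,Y_m)$-screening with probability at least $1-p$.
2. $X_j\ge\lambda\ell_j$, and $Y_m\le C_0\lambda\ell_j(\ell_m/\ell_j)^\gamma$ for $m\in\mathcal R$.
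3. For every $m<j$, at most $(j-m)/(4d)+C_0$ levels of $(m,j]$ lie outside $\mathcal R$.

Then $\mu(h)\ge\lambda/4$, and the system is not ordered.

*Proof.* Choose $s>0$ with $\psi_0+(9d+4)s\le\gamma$, and let $j_1=\lceil(1+s)j\rceil$. We prove by induction on $i\ge j_1$ that blocks of side $L=\ell_i$ are $(X_i,Y_i)$-screening with probability at least $1-L^{-s}$, where

$$
X_i=\lambda L\big(\tfrac14+i^{-1/2}\big),\qquad Y_i=\lambda L^{1-3s}.
$$

*Gap.* Apply Lemma 4 with the levels of $\mathcal R\cup[j_1,i)$ up to $m_*$. Its counting hypothesis follows from condition 3, since only $sj+1$ further levels are missing.

Because $\lambda\ge L^{\gamma-1}$, we have $L^{\psi_0+9ds}\le\lambda L^{1-4s}$. For a level $m\in\mathcal R$ with $m\le m_*$, condition 2 gives

$$
Y_m\le C_0\lambda L^{1-\gamma}L^{\gamma(1-6s)}\le C_0\lambda L^{1-4s}.
$$

For $j_1\le m\le m_*$, we have $Y_m\le\lambda L^{1-6s}$. Thus $\epsilon(B^+)\ge e^{-Y_i}$, except with probability $CL^{-2s}$.

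*Correlations.* Let $i'=\lfloor(1-s)i\rfloor$ if this is at least $j_1$, and let $i'=j$ otherwise. In both cases

$$
L^{s/2}\le L/\ell_{i'}\le CL^{2s},\qquad Y_i/X_{i'}\le CL^{-s}.
$$

Apply Lemma 5 from level $i'$. The right side of (11) is at least

$$
\big(1-\zeta-CL^{-s/2}\big)\,X_{i'}L/\ell_{i'} .
$$

If $i'=j$, then $\zeta\le1/2$, and this exceeds $X_i$. Otherwise $\zeta\le C/i$, while $(i')^{-1/2}-i^{-1/2}\ge c\,i^{-1/2}$, so it again exceeds $X_i$. The total failure probability is at most $L^{-s}$ when $j_0$ is large. This completes the induction.

By (A3), $\langle\sigma_0\sigma_x\rangle\le\phi_{\ell_i}(0)$ whenever $|x|\ge\ell_i$. This gives $\mu\ge\lambda/4$. The Borel–Cantelli lemma shows that $\langle\sigma_0\sigma_x\rangle\to0$ almost surely. ∎

Two consequences will be needed.

First, $h_c<\infty$. Take $j=j_0$, $\lambda=C_0=1$, $\mathcal R=[1,j]$ and $X_m=Y_m=\ell_m$. As $h\to\infty$ in a fixed volume, the gap diverges and $\phi$ vanishes, so the hypotheses hold.

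Second, the criterion is stable under small changes of $h$. The density of $R_x$ is decreasing and at most $1$. So the laws of the disorder in a region $\Lambda$ at fields $h$ and $h'$ have total variation distance at most

$$
|\Lambda|\,|\ln(h'/h)|. \tag{12}
$$

## IV. Analysis of the ordered phase

**Lemma 7.** Let $\alpha<\infty$. There is $c_1>0$ such that, if $A_j\le c_1\ell_j^{d/\alpha}$ at field $h$ for a sufficiently large $j$, then the system is ordered at some $h'>h$.

*Proof.* Fix a small $\beta>0$, and put $\ell=\ell_j$. Choose $t=c_2\ell^{d/\alpha}$, with $c_2$ so small that a block contains a site with $h_y\le he^{-t}$ with probability at least $1-\beta$. Select one such site in each block that has one.

Call two face-sharing blocks *linked* if both have selected sites, and these sites are at distance $D_{\Lambda,e^{t/8}}\le t/8$. Here $\Lambda$ is the ball of radius $3\ell$ around a corner of the first block. By (6), Lemma 1 and Markov's inequality, this has probability at least $1-3\beta$ when $c_1$ is small. By (12), it has probability at least $1-4\beta$ at some $h'>h$.

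Links have a bounded range of dependence, in units of blocks. By (A7), for small $\beta$ there is almost surely an infinite self-avoiding linked path, with selected sites $y_1,y_2,\dots$.

Divide time into intervals of length $e^{t/2}$, and define bonds on $\mathbb N\times\mathbb Z$.

- A vertical bond is open if the line $y_r$ has no cut during two consecutive intervals.
- A horizontal bond is open if, during the interval, the lines $y_r$ and $y_{r+1}$ are uncut and are connected inside their region $\Lambda$.

Condition on everything outside the space-time region of a bond. A cut then has probability at most $Che^{-t/2}$. For a horizontal connection there are about $e^{3t/8}/2$ disjoint time windows, each with conditional success probability at least $e^{-t/8}$. So each bond is open with conditional probability tending to $1$ as $j\to\infty$.

Each region meets a bounded number of others. By (A7), the bonds dominate a highly supercritical percolation on $\mathbb N\times\mathbb Z$. Hence $\inf_r\langle\sigma_{y_1}\sigma_{y_r}\rangle>0$. ∎

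The same comparison shows that $h_o>0$ for every $\alpha$. Use an infinite path of edges with $J\ge1/10$, and time intervals of length $h^{-1/2}$ with $h$ small.

## V. Analysis of the critical region

### A. Proof of Theorem 1

Run the flow of Section II E at a field $h$, in a fixed compact subset of $(0,\infty)$. Let $H$ be a large constant. We claim that

$$
A_j>H\ell_j^\gamma\quad\text{and}\quad(3\ell_j)^d|\ln(h'/h)|\le p/2
\ \Longrightarrow\ \text{Proposition 6 applies at }h'. \tag{13}
$$

We may assume that $j$ is the first level with $A_j>H\ell_j^\gamma$. Since $A_j\le A_0\ell_j$, this level is large when $H$ is large. For $m<j$ we have $A_m\le A_j(\ell_m/\ell_j)^\gamma$, and therefore

$$
a_j/a_m\ge(\ell_m/\ell_j)^{1-\gamma}\ge(\ell_m/\ell_j)^\theta .
$$

Thus (8) holds with $b=1$. In particular, there is a regular level $\tilde\jmath\le j$ with $j-\tilde\jmath\le C(d)$.

Take $\lambda=a_{\tilde\jmath}/32$, let $\mathcal R$ be the regular levels up to $\tilde\jmath$, and put $X_m=Y_m=A_m/32$. Conditions 2 and 3 of Proposition 6 hold at level $\tilde\jmath$, with $C_0$ depending only on $d$. Also $\lambda\ge\ell_{\tilde\jmath}^{\gamma-1}$ when $H$ is large.

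At field $h$, a block of a regular level fails to be screening with probability at most $p/2$. By (12), at $h'$ it fails with probability at most $p$. This is condition 1, so (13) follows.

*Order of the two edges.* If $\mu(h)>0$, then $A_j\ge\mu\ell_j$ eventually exceeds $H\ell_j^\gamma$. By (13) with $h'=h$, the system is not ordered. Hence $0<h_o\le h_c<\infty$.

*At $h_c$.* If some $A_j$ exceeded $H\ell_j^\gamma$, then (13) would give $\mu(h')>0$ for some $h'<h_c$. This is impossible, so

$$
A_j\le H\ell_j^\gamma\quad\text{for all }j. \tag{14}
$$

Lemma 1 now gives (3) at $h_c$, and monotonicity gives it for smaller $h$. In particular $\mu(h_c)=0$. The same argument proves (14) for the flow at any fixed $h<h_c$.

*Above $h_c$.* Let $j$ be the largest level with $(3\ell_j)^d\ln(h/h_c)\le p/2$. Since $\mu(h_c)=0$, (13) with $h'=h_c$ forces $A_j\le H\ell_j^\gamma$. Therefore

$$
\mu(h)\le a_j\le H\ell_j^{\gamma-1}\le C(h-h_c)^{(1-\gamma)/d}.
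$$

If no such level exists, the bound $\mu\le A_0$ suffices. This proves (4). ∎

### B. Proof of Theorem 2

Now $\psi=d/\alpha>1-\theta$, and $h_o\le h\le h_c$. The bound (14) holds for every $\gamma\in(\psi,1)$. Lemma 7 gives $A_j\ge c_1\ell_j^\psi$ for all large $j$. Thus

$$
A_j=\ell_j^{\psi+o(1)} .
$$

In (8) we may therefore take $b=\ell_j^{o(1)}$, uniformly in $m<j$. This gives

$$
\#\{\text{irregular levels in }(m,j]\}\le\frac{j-m}{4d}+o(j). \tag{15}
$$

*Typical correlation.* By (15), there is a regular level $m$ with $|x|^{1-o(1)}\le\ell_m\le|x|$. With probability at least $1-p$,

$$
\langle\sigma_0\sigma_x\rangle\le\phi_{\ell_m}(0)\le e^{-A_m/32}.
$$

So $\overline{D(0,x)}\ge|x|^{\psi-o(1)}$. The upper bounds on both the mean and the width follow from (3).

*Gap.* By (15), Lemma 4 applies for every small $s>0$, with $\psi_0=\psi$ and $Y_m=A_m/32$. So $-\ln\epsilon(\Lambda_L)\le L^{\psi+o(1)}$ in probability. Conversely, (A5) gives $\epsilon(\Lambda_L)\le2\min_xh_x$, and $\max_{\Lambda_L}R_x=L^{\psi+o(1)}$ in probability.

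*Width.* Fix a small $s>0$ and put $t=|x|^{\psi+s}$. Take two cubes containing $0$ and $x$ respectively, of side $\ell_m\asymp|x|^{1-s}$. Enclose both in a cube of side $\ell_j\asymp|x|$. By Harris' inequality, with probability at least $|x|^{-Cs}$ the following occur together:

- The two small cubes contain sites $y,y'$ with $R_y,R_{y'}\ge t$.
- All three cubes have $\Delta$ at most twice the bound of Lemma 1.

On this event, $y$ and $y'$ have correlation at least $e^{-t/4}$ in a time window of length $2e^{t/4}$. By (A5), their autocorrelations exceed $1/2$ up to time $3e^{t/2}$. Lemma 2 gives $D(y,y')\le\ln64$. Hence

$$
D(0,x)\le|x|^{(1-s)\psi+o(1)}\le\tfrac12\,\overline{D(0,x)} .
$$

It follows that $\operatorname{Var}D(0,x)\ge|x|^{2\psi-Cs-o(1)}$. Let $s\to0$.

*Averaged correlation.* Repeat the last argument with $y=0$ and $y'=x$. The event now has probability at least $c\,t^{-2\alpha}=c|x|^{-2d-2\alpha s}$, and on it $\langle\sigma_0\sigma_x\rangle\ge1/64$. Letting $s\to0$ completes (5). ∎

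## VI. Conclusion

For the box distributions of [4], and in every dimension $d\ge2$, the typical correlation length of the quantum Hamiltonian diverges at the edge of the disordered phase. The exponents of the typical correlation, whenever they exist, satisfy

$$
\psi\le1-\theta(d),\qquad\nu_{typ}\ge\theta(d)/d .
$$

For $d<\alpha<d/(1-\theta)$, the transition has Infinite Disorder scaling with the exact value $\psi=d/\alpha$. The log-correlation has a width with the same exponent as its mean, and the averaged correlation decays no faster than a power. No decimation approximation or scaling hypothesis enters these statements.

The constant $\theta$ is very small, so the bounds do not refine the numerical values of [3,4]. For the box distributions, we have not proved $\psi>0$, nor an upper bound on the log-gap at criticality. We have also not proved $h_o=h_c$. Theorem 2 holds on the whole closed interval $[h_o,h_c]$, and so at both definitions of the critical field.

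## Appendix: Reminder on the path integral and correlation inequalities

The imaginary-time measure is a limit of classical Ising ferromagnets on $\Lambda$ times a discrete time axis [9,14]. The classical inequalities below pass to this limit.

**(A1) Random-cluster representation** [9,14,15]. Place cuts at rate $h_x$ on each time line and bridges at rate $2J_{xy}$ between neighbouring lines. Weight each configuration by $2^{\#\text{clusters}}$. Spin correlations are then connection probabilities. The measure satisfies FKG, and its conditional laws increase with the configuration conditioned on. They lie between the free and wired measures. They also lie between independent percolations with (cut, bridge) rates $(2h_x,J_{xy})$ and $(h_x,2J_{xy})$.

**(A2) Griffiths inequalities.** Correlations increase with the domain and the couplings, and decrease with the fields. Moreover, $\langle\sigma_a\sigma_c\rangle\ge\langle\sigma_a\sigma_b\rangle\langle\sigma_b\sigma_c\rangle$.

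**(A3) Simon–Lieb inequality** [16]. For classical couplings $\kappa_{uv}\ge0$, with $a\in S$ and $b\notin S$,

$$
\langle\sigma_a\sigma_b\rangle\le\sum_{u\in S,\,v\notin S}\langle\sigma_a\sigma_u\rangle_S\,\tanh(\kappa_{uv})\,\langle\sigma_v\sigma_b\rangle .
$$

In continuous time, the weight $\tanh\kappa_{uv}$ becomes $J_{uv}\,dt$ on a spatial boundary and $1$ on a temporal boundary. Taking $b$ to be a wired exterior bounds the probability of leaving $S$. For a spatial region $S$, integration over time gives

$$
G_\Lambda(x,y)\le\sum_{u\in S,\,v\in\Lambda\setminus S}G_S(x,u)J_{uv}G_\Lambda(v,y).
$$

**(A4) Messager–Miracle-Solé inequality** [17]. In a reflection-symmetric domain, if $a$ and $b$ lie on the same side of the mirror, reflecting $b$ decreases $\langle\sigma_a\sigma_b\rangle$. So ground-state correlations decrease with $|t|$. Reflecting about time $(t+T)/2$ and using (A2) also gives

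$$
\langle\sigma_x(0)\sigma_y(t)\rangle_{\Lambda,3T}\ge\langle\sigma_x(0)\sigma_y(T)\rangle_{\Lambda,T}\qquad(0\le t\le T).
$$

**(A5) Gap.** The spectral theorem gives $\langle\sigma_x(0)\sigma_y(t)\rangle_\Lambda\le e^{-\epsilon(\Lambda)|t|}$. For connected $\Lambda$, Perron–Frobenius in the $\sigma^x$ basis shows that $\epsilon(\Lambda)$ is the exact decay rate. By (A2), $\epsilon$ decreases with $\Lambda$, and every autocorrelation is at least that of an isolated spin, $e^{-2h_x|t|}$. Conditioning on the clusters that meet times $\pm\tau$ gives

$$
\langle\sigma_x\sigma_y\rangle_\Lambda\le\langle\sigma_x\sigma_y\rangle_{\Lambda,\tau}+2|\Lambda|e^{-\epsilon(\Lambda)\tau}.
$$

**(A6) Finite-time criterion.** Suppose $\langle\sigma_x(0)\sigma_y(T)\rangle_{\Lambda,T}\le1/(2e|\Lambda|)$ for all $x,y\in\Lambda$. Iterating (A3) in time then gains a factor $e^{-1}$ per interval $T$, so $\epsilon(\Lambda)\ge1/T$.

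**(A7) Domination** [18]. Suppose each event in a family has conditional probability at least $1-\beta$, given all the others except a bounded number of neighbours. Then the family dominates independent events whose probability tends to $1$ as $\beta\to0$.

## References

1. D. S. Fisher, Phys. Rev. B **51**, 6411 (1995).
2. O. Motrunich, S.-C. Mau, D. A. Huse and D. S. Fisher, Phys. Rev. B **61**, 1160 (2000).
3. I. A. Kovács and F. Iglói, Phys. Rev. B **82**, 054437 (2010).
4. C. Monthus and T. Garel, arXiv:1206.6997.
5. C. Pich, A. P. Young, H. Rieger and N. Kawashima, Phys. Rev. Lett. **81**, 5916 (1998).
6. J. Choi and S. K. Baek, arXiv:2310.14756; C. Krämer, J. A. Koziol, A. Langheld, M. Hörmann and K. P. Schmidt, arXiv:2403.05223.
7. D. Karevski, Y.-C. Lin, H. Rieger, N. Kawashima and F. Iglói, arXiv:cond-mat/0009144.
8. M. Campanino, A. Klein and J. F. Perez, Commun. Math. Phys. **135**, 499 (1991).
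9. M. Aizenman, A. Klein and C. M. Newman, in *Phase Transitions: Mathematics, Physics, Biology* (World Scientific, 1993).
10. A. Klein, Ann. Probab. **22**, 1227 (1994).
11. J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, Phys. Rev. Lett. **57**, 2999 (1986).
12. T. Senthil and S. Sachdev, Phys. Rev. Lett. **77**, 5292 (1996).
13. M. Damron, J. Hanson and P. Sosoe, arXiv:1708.03643.
14. J. E. Björnberg and G. R. Grimmett, J. Stat. Phys. **136**, 231 (2009).
15. G. Grimmett, *The Random-Cluster Model* (Springer, 2006).
16. B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, ibid. **77**, 127 (1980); H. Duminil-Copin and V. Tassion, ibid. **343**, 725 (2016).
17. A. Messager and S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977).
18. T. M. Liggett, R. H. Schonmann and A. M. Stacey, Ann. Probab. **25**, 71 (1997).
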